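\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\SC}{\mathbb C}
\newcommand{\SR}{\mathbb R}
\newcommand{\SZ}{\mathbb Z}
\newcommand{\ST}{\mathbb T}
\newcommand{\SD}{\mathbb D}
\newcommand{\SB}{\mathbb B}
\newcommand{\SE}{\mathbb E}
\newcommand{\SF}{\mathbb F}
\newcommand{\SK}{\mathbb K}
\newcommand{\SP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
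\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The approximation property for $H^\infty$]
{Failure of the approximation property for $H^\infty$ in polydiscs and
bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H^\infty(\SD^n)$ fails Grothendieck's approximation property
when $n\geq4$. The proof uses two Hardy martingales, running in opposite
directions, to produce quotients of $H^\infty$ to which a trace argument of
Enflo and Szankowski applies. The conclusion extends to every bounded symmetric
domain, with the possible exception of balls, Lie balls, products of a disc with
a ball, and the tridisc.
\end{abstract}

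\maketitle

\section{Introduction}

Let $D$ be a domain in $\SC^n$, and let $H^\infty(D)$ be the space of bounded
holomorphic functions in $D$, with the supremum norm. A Banach space $X$ has the
\emph{approximation property} (AP) if its identity operator can be approximated,
uniformly on each compact set, by operators of finite rank. By a theorem of
Grothendieck, see \cite[Theorem 1.e.4]{LT}, $X$ fails the AP if and only if
there are sequences $x_i\in X$ and $\phi_i\in X^*$ such that
\begin{equation}\label{sum}
\sum_i\big(\|\phi_i\|\,\|x_i\|\big)^\gamma<\infty
\end{equation}
holds with $\gamma=1$, and
\begin{equation}\label{trace}
\sum_i\phi_i(x)\,x_i=0\quad\text{for all }x\in X,\qquad\text{while}\qquad
\sum_i\phi_i(x_i)=1.
\end{equation}
We say that $X$ fails the AP \emph{strongly} if this can be arranged with some
$\gamma\in(0,1)$. Both kinds of failure pass from a complemented subspace to the
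whole space.

Whether $H^\infty$ has the AP is a classical problem. After Enflo's
counterexample \cite{En}, the question was raised for the two spaces
$B(\ell^2)$ and $H^\infty(\SD)$, where $\SD$ is the unit disc; see
\cite[\S1.e]{LT}. Szankowski \cite{Sz2} gave a negative answer for the first. We
give a negative answer for $H^\infty$ in four or more variables.

\begin{theorem}\label{th1}
If $n\geq4$, then $H^\infty(\SD^n)$ fails the approximation property, and does
so strongly.
\end{theorem}

In one variable, the earlier results point in the positive direction. Bourgain
and Reinov \cite{BR} showed that $H^\infty(\SD)$ has the AP up to a logarithmic
factor, and Jones \cite{Jo} showed that $BMO$ has it; see also \cite{Br}. Uniform
algebras without the AP can be built from a Banach space which already fails it
\cite{Mi}, and the same goes for $H^\infty$ of infinite dimensional domains
\cite{Mu}. We know of no bounded convex domain in $\SC^n$ for which the question
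had been decided.

\medskip

Our motivation is the structure of Hardy spaces in bounded symmetric domains. In
the ball $\SB_n$ this structure is studied through the Cauchy--Szeg\"o
projection. Ballesta Yag\"ue and Garrig\'os \cite{BG}, answering a question from
\cite{BB}, proved that in irreducible tube type domains of higher rank this
projection has only the trivial $L^p$--$L^q$ bounds, and deduced that the duals
of the Hardy spaces behave very differently from those in the ball. One may then
ask which linear properties of $H^p(D)$ survive in higher rank. The AP is among
the weakest of these. For $1\leq p<\infty$ it follows at once by taking Fej\'er
means of homogeneous expansions. For $p=\infty$ it is lost in almost every
domain.

\begin{theorem}\label{th2}
Let $D$ be a bounded symmetric domain which is not a ball, a Lie ball, a product
$\SD\times\SB_m$ with $m\geq1$, or $\SD^3$. Then $H^\infty(D)$ fails the
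approximation property strongly.
\end{theorem}

This covers all domains of rank at least three other than $\SD^3$, all
irreducible domains of rank two which are not of tube type, and
$\SB_2\times\SB_2$. Our method decides nothing for the excluded domains, the disc
among them. The following consequence includes a restatement in purely function
theoretic terms. Here $D$ is in its standard (convex and circular) realization,
and $A(D)=H^\infty(D)\cap C(\overline D)$.

\begin{corollary}\label{cor1}
Let $D$ be as in Theorem \ref{th2}.
\begin{enumerate}
\item There are a Banach space $Z$ and a holomorphic map $D\to Z$ with relatively
compact range which is not a uniform limit of finite sums $\sum_jh_j(z)e_j$, with
$h_j\in H^\infty(D)$ and $e_j\in Z$.
\item $A(D)^{**}$ fails the AP, and $A(D)$ fails the uniform approximation
property.
\end{enumerate}
\end{corollary}

The proof has three ingredients. The first is a family of lattices of the form
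$\ell^\infty(\ell^2(\ell^\infty(\ell^2(\dots))))$ in which consecutive normalized
traces are very close. The telescoping of traces is due to Enflo \cite{En}, and
its form with Walsh functions and flips of one binary digit to Szankowski
\cite{Sz1}. In our lattices each variable can be detected through its effect on
the previous one, a device suggested by an example in game theory \cite{GPR}. The
second ingredient realizes these lattices as quotients of $H^\infty$. It orders
the scales of two groups of variables in opposite ways, as in Carleson's
counterexample \cite{Ca}, and splits each $\ell^\infty$ index into two random
summands, as in additive secret sharing. The third lifts $N$ vectors from the
quotient, linearly, with a loss of only $N^{1/p}$. It is a vector valued relative
of the theorems on lacunary coefficients of bounded analytic functions in
\cite{Fo,Ki}, and uses Hardy martingales \cite{Ga} and analytic cut-off functions
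in the tradition of \cite{Bo}.

Theorem \ref{th1} is proved in \S\ref{S2}, in the form of a statement about one
fixed operator (Theorem \ref{th3}). In \S\ref{S3} we factor this operator through
$H^\infty$ of other domains and obtain Theorem \ref{th2}. Corollary \ref{cor1} is
deduced in \S\ref{S4}.

\section{Proof of Theorem \ref{th1}}\label{S2}

Throughout, $\ST=\SR/2\pi\SZ$ carries its normalized measure, and $\cU$ is a
fixed free ultrafilter on the positive integers.

\subsection{A reduction}\label{S21}

We write the points of $\ST^4$ as $(s,\theta,s',\theta')$, the points of $\SC^4$
as $(z,\zeta,z',\zeta')$, and the imaginary parts of the latter as
$(y,v,y',v')$. Let
\[
\Sigma=\big\{(\alpha,\eta)\in\SZ^2:\ \alpha\geq\eta^2+2\big\},\qquad
\cT=\big\{f\in L^\infty(\ST^4):\ \operatorname{supp}\widehat f\subset
\Sigma\times\Sigma\big\}.
\]
Each $f\in\cT$ has a holomorphic extension to $\{y>0,\ y'>0\}$, namely
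\[
\widetilde f(z,\zeta,z',\zeta')=\sum\widehat f(\alpha,\eta,\alpha',\eta')\,
e^{i(\alpha z+\eta\zeta+\alpha'z'+\eta'\zeta')}.
\]

\begin{lemma}\label{L_ext}
We have $|\widetilde f|\leq\Gamma(y,v)\,\Gamma(y',v')\,\|f\|_\infty$, where
\[
\Gamma(y,v)\leq Ce^{v^2/y}\quad\text{for all }y>0,\ v\in\SR,\qquad
\Gamma(y,v)\leq e^{-y-v}\quad\text{if }|v|<y.
\]
\end{lemma}

\begin{proof}
Let $\Gamma(y,v)$ be the infimum of the norms of the measures on $\ST^2$ whose
Fourier coefficients equal $e^{-\alpha y-\eta v}$ on $\Sigma$. The bound for
$\widetilde f$ follows by convolution. If $|v|<y$, then on $\Sigma$
\[
e^{-\alpha y-\eta v}=e^{-y-v}\,e^{-|\alpha+\eta-2|(y+v)/2}\,
e^{-|\alpha-\eta|(y-v)/2},
\]
and the last two factors come from (modulated) Poisson measures, of norm one.

In general, let $m_b(\alpha,\eta)=e^{-\alpha-b\eta}\chi(\alpha-\eta^2)$, where
$\chi$ is smooth, vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. On
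the support of $m_b$ we have $|b\eta|\leq(b^2+\alpha+1)/2$, so the derivatives of
$m_b$ of order at most two have norm at most $Ce^{b^2}$ in $L^2(\SR^2)$. Hence
$m_b$ is the Fourier transform of a function with $L^1$ norm at most $Ce^{b^2}$,
and so is $m_b(y\alpha,\sqrt y\,\eta)$. Take $b=v/\sqrt y$ and periodize.
\end{proof}

Consider the domain
\[
W=\big\{y>0,\ y'>0,\quad 2|v|<\min(1,y)\min(1,y'),\quad 2|v'|<\min(1,y')\big\}
\]
and the operator $\iota:\cT\to H^\infty(W)$ given by $\iota f=\widetilde f|_W$.
We shall prove the following.

\begin{theorem}\label{th3}
Let $X$ be a Banach space. If $\iota=U'U$ for some bounded operators
$U:\cT\to X$ and $U':X\to H^\infty(W)$, then $X$ fails the AP strongly.
\end{theorem}

This implies Theorem \ref{th1}. Indeed, the coordinates $z\pm\zeta$ identify
$\cP=\{(z,\zeta):|v|<y\}$ with a product of two half-planes, and
$W\subset\cP\times\cP$. By Lemma \ref{L_ext}, $\iota$ factors through
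$H^\infty(\cP\times\cP)\cong H^\infty(\SD^4)$, which is complemented in
$H^\infty(\SD^n)$ for $n\geq4$.

\subsection{A family of lattices}\label{S22}

For $j\geq1$, let $q_j=2^{2^j}$ and let $\SF_j$ be the field with $q_j$ elements,
written as strings of $2^j$ bits. A point $c_j=(\tau_j,u_j)$ of
$\cC_j=\SF_j\times\SF_j^5$ is then a string of $6\cdot2^j$ bits, beginning with
those of $\tau_j$. We cut $c_{j+1}$ into five consecutive \emph{words}
$\kappa_1,\dots,\kappa_5$. The first four are the quarters of $\tau_{j+1}$, and
each takes $q_j^{1/2}$ values. The fifth is $u_{j+1}$, and takes $q_j^{10}$
values.

For each $j$ and $l$, assign to the values $\kappa$ of the $l$-th word distinct
monic polynomials $P_\kappa\in\SF_j[\tau]$ of degree $11$ with no constant term.
If $\beta\in\SF_j$ and $\kappa\neq\kappa'$, then each of the equations
\begin{equation}\label{roots}
P_\kappa(\tau)=\beta,\qquad P_\kappa(\tau)-P_{\kappa'}(\tau)=\beta
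\end{equation}
has at most $11$ solutions.

Let $\cC=\prod_j\cC_j$, with the uniform probability $\SP$ and the pairing
$\langle f,g\rangle=\int fg\,d\SP$. Let $E_J$ be the space of complex functions
on $\cC$ which depend only on $c_1,\dots,c_J$. We write $E=\bigcup_JE_J$, and
$\SE_J:E\to E_J$ for the conditional expectation.

For fixed $J$, introduce variables $a_j\in\SF_j^5$ by
\begin{equation}\label{change}
u_J=a_J,\qquad u_{j,l}=a_{j,l}+P_{\kappa_l(c_{j+1})}(\tau_j),\quad
j<J,\ \ 1\leq l\leq5.
\end{equation}
Solving from $j=J$ downwards, we see that $(a_j,\tau_j)_{j\leq J}$ are
coordinates in $\cC_1\times\dots\times\cC_J$. For $f\in E_J$, put
\[
M_0f=|f|^2,\qquad M_jf=\max_{a_j}\,\frac1{q_j}\sum_{\tau_j}M_{j-1}f,\qquad
\|f\|_J=(M_Jf)^{1/2},
\]
where $c_{j+1},\dots,c_J$ are kept fixed when computing $M_jf$, which is a
function of these variables. The mean of $M_{j-1}f$ in $c_j$ is at most $M_jf$,
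so $\|f\|_{L^2}\leq\|f\|_J$. Finally, for $f,g\in E$, let
\[
\|f\|=\sup_J\|\SE_Jf\|_J,\qquad
\|g\|_*=\limsup_{J\to\infty}\ \sup\big\{|\langle h,g\rangle|:\ h\in E_J,\
\|h\|_J\leq1\big\}.
\]

Regard $c\in\cC$ as an infinite string of bits, and let $\cW_n$ be the set of the
$2^n$ Walsh functions of its first $n$ bits. Each of them has $\|w\|\leq1$ and
$\|w\|_*\leq1$. We define
\begin{equation}\label{Tn}
T_n=2^{-n}\sum_{w\in\cW_n}w\otimes w\ \in E\otimes E.
\end{equation}
As a function on $\cC\times\cC$, this is the indicator of the pairs whose first
$n$ bits agree. Let $n_j$ be the total length of $c_1,\dots,c_j$, and note that
$q_j^{12}\leq2^{n_{j+1}}\leq q_j^{24}$.

\begin{lemma}\label{L_trace}
For each $j\geq1$ we can write
$T_{n_{j+1}}-T_{n_j}=\sum_{i\in I_j}g_i\otimes f_i$, with $f_i,g_i\in E_{j+1}$
and
\[
\#I_j\leq q_j^{40},\qquad\|f_i\|\leq1,\qquad
\sum_{i\in I_j}\|g_i\|_*\leq C\,q_j^{-1/5}.
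\]
\end{lemma}

\begin{proof}
Fix $n_j<n\leq n_{j+1}$, and suppose that the $n$-th bit lies in the $l$-th word
of $c_{j+1}$. Given values $\nu=(\nu_1,\dots,\nu_l)$ of the first $l$ words, and
$\beta\in\SF_j$, consider the condition
\begin{equation}\label{curve}
u_{j,l}=\beta+P_{\nu_l}(\tau_j).
\end{equation}
Let $B$ be the set where \eqref{curve} holds and $c_{j+1}$ begins with $\nu$. Let
$B'$ be the set where \eqref{curve} holds and $c_{j+1}$ agrees with $\nu$ before
position $n$, but not at position $n$. The sets $B$ partition $\cC$, and there
are at most $q_j^{13}$ of them. If $c\in B$, and $c'$ has the same first $n-1$
bits as $c$, then $c'\in B'$ exactly when their $n$-th bits differ. Hence
\begin{equation}\label{flip}
T_{n-1}-T_n=2^{1-n}\sum_B\sum_{w\in\cW_{n-1}}(w\one_B)\otimes(w\one_{B'}).
\end{equation}
We claim that
\begin{equation}\label{claim}
\|w\one_B\|_*\leq\SP(B)\,q_j^{l/4}\qquad\text{and}\qquad
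\|w\one_{B'}\|\leq4\,q_j^{-(l+1)/4}.
\end{equation}

For the first bound, let $J>j$ and $h\in E_J$. When $c_{j+1}$ begins with $\nu$,
condition \eqref{curve} just says that $a_{j,l}=\beta$. So, for such $c_{j+1}$
and fixed $c_{j+2},\dots,c_J$, the mean of $|h|^2$ over the corresponding section
of $B$ is at most $M_jh$. Next, the mean of $M_jh$ over the $c_{j+1}$ beginning
with $\nu$ is at most $q_j^{l/2}M_{j+1}h$. For $l\leq4$ this is because these
$c_{j+1}$ have probability $q_j^{-l/2}$, and for $l=5$ because
$M_jh\leq q_{j+1}M_{j+1}h$ pointwise. Averaging in the remaining variables we get
$\int_B|h|^2\,d\SP\leq\SP(B)\,q_j^{l/2}\|h\|_J^2$, and the Cauchy--Schwarz
inequality gives the bound.

For the second, let $f=w\one_{B'}$. We check that
$\|\SE_Jf\|_J^2\leq11\,q_j^{-(l+1)/2}$ for all $J$.
\begin{itemize}
\item Let $J>j$. On $B'$ we have $\kappa_l\neq\nu_l$, and \eqref{curve} reads
$P_{\kappa_l}(\tau_j)-P_{\nu_l}(\tau_j)=\beta-a_{j,l}$. By \eqref{roots},
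$M_jf\leq11/q_j$. Also $M_jf=0$ unless $\tau_{j+1}$ begins with
$\nu_1,\dots,\nu_{l-1}$. Thus $M_{j+1}f\leq11\,q_j^{-1}q_j^{-(l-1)/2}$.
\item Let $J=j$. Then $|\SE_jf|\leq q_j^{-(l-1)/2}$, and $\SE_jf=0$ unless
\eqref{curve} holds. Now $u_j=a_j$, so \eqref{roots} gives
$\|\SE_jf\|_j^2\leq11\,q_j^{-1}q_j^{-(l-1)}$.
\item Let $J<j$. Since $B'$ is independent of $c_1,\dots,c_J$, we have
$|\SE_Jf|\leq\SP(B')\leq q_j^{-(l+1)/2}$.
\end{itemize}

This proves \eqref{claim}. So \eqref{flip} has at most $q_j^{37}$ terms, and the
products of the norms of their two factors add up to at most $4q_j^{-1/4}$. It
remains to sum over the $12\cdot2^j\leq q_j^3$ values of $n$, and to move scalars
from one factor to the other.
\end{proof}

\subsection{Two-sided Hardy martingales}\label{S23}

Let $\Lambda$ be a finite set and $\SK=\Lambda\times\ST$. We write the points of
$\SK^L$ as $\omega=(x,t)$, with $x\in\Lambda^L$ and $t\in\ST^L$. Let $\cA_L$ be
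the closed span in $C(\SK^L)$ of the functions
\begin{equation}\label{basic}
g(x_1,\dots,x_k)\,e^{i(r_1t_1+\dots+r_kt_k)},\qquad
1\leq k\leq L,\quad r\in\SZ^k,\quad r_k\geq1.
\end{equation}
This is a closed algebra without unit, whose elements have mean zero in $t$ for
each $x$. A continuous function belongs to $\cA_L$ if and only if every term of
its Fourier series in $t$ has the form \eqref{basic}. We define $\cA_L'$ in the
same way, after reversing the order of the indices $1,\dots,L$.

Fix $2\leq p<\infty$ and a finite dimensional subspace $Y$ of $\ell^p$. In this
subsection all constants depend only on $p$. Let $\cM_L(Y)$ be the space of
continuous functions $F:\SK^L\times\SK^L\to Y$ such that
\[
F(\cdot,\omega')\in\cA_L\otimes Y\quad\text{and}\quad
F(\omega,\cdot)\in\cA'_L\otimes Y\qquad\text{for all }\omega,\omega'.
\]
The \emph{diagonal coefficients} of $F$ are
\[
\pi_kF(x,x')=\iint F(x,t;x',t')\,e^{-i(t_k+t'_k)}\,dt\,dt',\qquad1\leq k\leq L.
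\]
Observe that $\pi_kF$ depends only on $x_1,\dots,x_k$ and $x'_k,\dots,x'_L$. Our
aim is to reduce the supremum of $F$ while keeping control of these coefficients.

Let $\cR_L$ be the set of probability measures on $\SK^L$ which annihilate
$\cA_L$. For $G\in\cA_L\otimes Y$, let $\sigma(G)$ be the least $\sigma\geq0$
such that
\[
\|a+G\|^2_{L^p(\mu;Y)}\leq\|a\|^2+\sigma^2\qquad
\text{for all }a\in Y,\ \mu\in\cR_L.
\]

\begin{lemma}\label{L_sigma}
The function $\sigma$ is a seminorm, and
\[
\sup_{\mu\in\cR_L}\|G\|_{L^p(\mu;Y)}\leq\sigma(G)\leq
\sqrt{p-1}\,\sup_{\mu\in\cR_L}\|G\|_{L^p(\mu;Y)}.
\]
\end{lemma}

\begin{proof}
The first inequality is the case $a=0$. The second is the usual smoothness
estimate in $L^p$. For $a\neq0$, let $\psi(u)=\|a+uG\|^2_{L^p(\mu;Y)}$,
$u\in\SR$. Then $\psi'(0)=0$ because $\int G\,d\mu=0$, and H\"older's inequality
gives $\psi''\leq2(p-1)\|G\|^2_{L^p(\mu;Y)}$. Homogeneity is clear. For the
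triangle inequality, write
$a+G+G'=(\vartheta a+G)+((1-\vartheta)a+G')$, where $\vartheta\in[0,1]$ satisfies
$\sigma(G)=\vartheta(\sigma(G)+\sigma(G'))$.
\end{proof}

Let $\sigma'$ be the analogous seminorm on $\cA'_L\otimes Y$, and for
$F\in\cM_L(Y)$ put
\[
\sigma_*(F)=\max\Big\{\sup_{\omega'}\sigma\big(F(\cdot,\omega')\big),\
\sup_\omega\sigma'\big(F(\omega,\cdot)\big)\Big\}.
\]
In the next lemma a point of $\SK^{2L}$ is split into its two halves,
$\omega=(\omega^1,\omega^2)$, and likewise for $\omega'$, $x$ and $x'$.

\begin{lemma}\label{L_double}
There are constants $C$ and $\la_1$ with the following property. Let
$F\in\cM_L(Y)$ satisfy $\sigma_*(F)\leq2$ and $\|F\|_\infty\leq\la$, where
$\la\geq\la_1$. Then there is $F^\sharp\in\cM_{2L}(Y)$ with
\[
\|F^\sharp\|_\infty\leq\tfrac34\la,\qquad
\sigma_*(F^\sharp)\leq\big(1+C\la^{-\frac1{2p}}\big)\,\sigma_*(F),
\]
and such that, for $1\leq k\leq L$,
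\[
\pi_kF^\sharp(x,x')=\tfrac1{\sqrt2}\,\pi_kF(x^1,x'^1),\qquad
\pi_{L+k}F^\sharp(x,x')=\tfrac1{\sqrt2}\,\pi_kF(x^2,x'^2).
\]
\end{lemma}

\begin{proof}
For real $u\in C(\SK^L)$ we have
\[
\inf_{h\in\cA_L}\max\,(u-\Re h)=\max_{\mu\in\cR_L}\int u\,d\mu.
\]
This follows from the Hahn--Banach theorem, since the left side is sublinear in
$u$ and the linear functionals below it are the elements of $\cR_L$. For
$u=\|F(\cdot,\omega')\|$ the right side is at most $2$. Using a partition of
unity in $\omega'$, we obtain a continuous function $h$ on $\SK^L\times\SK^L$
with $h(\cdot,\omega')\in\cA_L$ and $\Re h\geq\|F\|-3$. Put $\delta=\la^{-1/2}$
and $\Phi=e^{-\delta h}$. Then
\begin{equation}\label{Phi}
\Phi(\cdot,\omega')-1\in\cA_L,\qquad|\Phi|\leq e^{3\delta}e^{-\delta\|F\|}.
\end{equation}
For $\mu\in\cR_L$ and fixed $\omega'$, it follows that
$\int|\Phi-1|^2d\mu=\int|\Phi|^2d\mu-1\leq e^{6\delta}-1$, and therefore
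\begin{equation}\label{Phip}
\|\Phi(\cdot,\omega')-1\|_{L^p(\mu)}\leq C\delta^{1/p}.
\end{equation}
Let $\Psi$ be the function obtained in the same way with the roles of the two
variables exchanged, so that $\Psi(\omega,\cdot)-1\in\cA_L'$. Using a subscript
$i=1,2$ for evaluation at $(\omega^i,\omega'^i)$, we define
\[
F^\sharp=\tfrac1{\sqrt2}\,\big(F_1\Phi_2+\Psi_1F_2\big).
\]

At a point where $\|F_1\|\geq\|F_2\|$, the bound in \eqref{Phi} and its analogue
for $\Psi$ give
\[
\sqrt2\,\|F^\sharp\|\leq e^{3\delta}\big(\|F_1\|+\|F_1\|e^{-\delta\|F_1\|}\big)
\leq e^{3\delta}\big(\la+\la^{1/2}\big).
\]
The other case is symmetric. So $\|F^\sharp\|_\infty\leq\frac34\la$ if $\la_1$ is
large.

Now fix $\omega'$, and write
\begin{equation}\label{forward}
\sqrt2\,F^\sharp=F_1+G,\qquad G=F_1(\Phi_2-1)+\Psi_1F_2.
\end{equation}
The product of a continuous function of $\omega^1$ with an element of $\cA_L$ in
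the variable $\omega^2$ belongs to $\cA_{2L}$. Hence
$F^\sharp(\cdot,\omega')\in\cA_{2L}\otimes Y$. For the same reason, and since
$\cA_L$ is separable, if $\mu\in\cR_{2L}$ then almost all its conditional
measures given $\omega^1$ lie in $\cR_L$. So does its marginal $\mu_1$ in
$\omega^1$. By Lemma \ref{L_sigma} and \eqref{Phip},
\[
\sigma\big(G(\omega^1,\cdot)\big)\leq
b(\omega^1):=C\delta^{1/p}\|F_1\|+e^{3\delta}\sigma_*(F),
\]
and $\|b\|_{L^p(\mu_1)}\leq(1+C\delta^{1/p})\sigma_*(F)$. Integrating first in
$\omega^2$, and then using Minkowski's inequality, we find for $a\in Y$
\begin{align*}
\|a+F_1+G\|^2_{L^p(\mu;Y)}
&\leq\Big\|\,\|a+F_1\|^2+b^2\Big\|_{L^{p/2}(\mu_1)}\\
&\leq\|a\|^2+\sigma_*(F)^2+(1+C\delta^{1/p})^2\sigma_*(F)^2.
\end{align*}
This is the required bound for $\sigma(F^\sharp(\cdot,\omega'))$. Moreover, $G$
has mean zero in the second half of the variables $t$, so \eqref{forward} gives
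the formula for $\pi_kF^\sharp$.

Finally, fix $\omega$ and write
$\sqrt2F^\sharp=F_2+[F_2(\Psi_1-1)+\Phi_2F_1]$. In the reversed order the second
half comes first. So the same argument shows that
$F^\sharp(\omega,\cdot)\in\cA'_{2L}\otimes Y$, and gives the bound for $\sigma'$
and the formula for $\pi_{L+k}F^\sharp$.
\end{proof}

\subsection{Lifting the lattices}\label{S24}

Let $\cD_L$ be the space of families $b=(b_k)_{k=1}^L$ of complex functions on
$\Lambda^L\times\Lambda^L$ such that $b_k$ depends only on $x_1,\dots,x_k$ and
$x'_k,\dots,x'_L$, with the norm
\[
\|b\|=\max_{x,x'}\Big(\sum_k|b_k(x,x')|^2\Big)^{1/2}.
\]
Let $\cM^1_L$ be the finite dimensional space of those $F\in\cM_L(\SC)$ which
are trigonometric polynomials of degree at most one in each $t_k$ and $t'_k$. We
write $\pi F=(\pi_kF)_k\in\cD_L$.

\begin{proposition}\label{P_lift}
Let $J\geq1$ and $2\leq p<\infty$, and let $(f_i)$ be a sequence which spans
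$E_J$ and satisfies $\sum_i\|f_i\|_J^p\leq1$. Then, for suitable $\Lambda$ and
$L$, there are a linear map $f\mapsto F_f$ from $E_J$ into $\cM^1_L$ and a linear
contraction $S:\cD_L\to(E_J,\|\cdot\|_J)$ such that
\[
S\pi F_f=f\quad\text{for all }f\in E_J,\qquad\sup_i\|F_{f_i}\|_\infty\leq C_p.
\]
The constant $C_p$ depends only on $p$.
\end{proposition}

\begin{proof}
\emph{Step 1: a formula for the norm.} Let $L$ be any multiple of
$L_0=q_1\cdots q_J$. Identify the set $\SF_j$ with $\{0,\dots,q_j-1\}$, and define
the digits $\tau_j(k)$ of $k\in\{1,\dots,L\}$ by
\[
k-1\equiv\tau_1+q_1\tau_2+\dots+q_1\cdots q_{J-1}\tau_J\pmod{L_0}.
\]
For each $j\leq J$, divide $\{1,\dots,L\}$ into consecutive intervals of length
$q_1\cdots q_j$, called $j$-intervals. A \emph{strategy} $\ba$ assigns an element
$\ba(I)\in\SF_j^5$ to every $j$-interval $I$, for all $j\leq J$. Let $c(k,\ba)$ be
the point of $\cC_1\times\dots\times\cC_J$ whose coordinates in \eqref{change}
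are $\tau_j=\tau_j(k)$ and $a_j=\ba(I)$, where $I$ is the $j$-interval containing
$k$. Maximizing first over the values on the $1$-intervals, then on the
$2$-intervals, and so on, we see that
\begin{equation}\label{game}
\|f\|_J^2=\max_{\ba}\frac1L\sum_{k=1}^L|f(c(k,\ba))|^2,
\end{equation}
and that the maximum is attained at an $L_0$-periodic strategy.

\medskip

\emph{Step 2: the operator $S$.} Take $\Lambda=\prod_{j\leq J}\SF_j^5$. To
$x,x'\in\Lambda^L$ we attach the strategy
\[
\ba_{x,x'}(I)=(x_{\min I})_j+(x'_{\max I})_j,\qquad I\text{ a $j$-interval}.
\]
Then $c(k,\ba_{x,x'})$ depends only on
$\xi_k=(x_1,\dots,x_k,x'_k,\dots,x'_L)$.

Let $(x,x')$ be uniformly distributed. Different intervals use different
components of $(x,x')$. So, conditionally on $\ba_{x,x'}=\ba$, the pairs of
summands above are independent of each other and of the unused components, and
each single summand is uniform. If $k\notin I$, then $\xi_k$ contains exactly one
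of the two summands of $\ba(I)$. It follows that \emph{the conditional law of
$\xi_k$ depends on $\ba$ only through $c(k,\ba)$.} Thus, for $b\in\cD_L$, we may
write
\[
\SE\big[b_k\,\big|\,\ba_{x,x'}=\ba\big]=b_k^\circ\big(c(k,\ba)\big),
\]
where $b_k^\circ$ is defined on the points $c$ with $\tau_j=\tau_j(k)$ for all
$j$. By Jensen's inequality,
\begin{equation}\label{jensen}
\sum_k|b_k^\circ(c(k,\ba))|^2\leq\|b\|^2\qquad\text{for every }\ba.
\end{equation}
Define $Sb(c)$ as $L^{1/2}$ times the mean of $b_k^\circ(c)$ over the $L/L_0$
values of $k$ whose digits are those of $c$. If $\ba$ is periodic, then
$c(k,\ba)$ is the same for all these $k$, and by convexity
$L^{-1}\sum_k|Sb(c(k,\ba))|^2$ is at most the left side of \eqref{jensen}. So
$\|Sb\|_J\leq\|b\|$ by \eqref{game}. Clearly
\begin{equation}\label{Sb}
Sb=f\qquad\text{if}\qquad b_k(x,x')=L^{-1/2}f\big(c(k,\ba_{x,x'})\big).
\end{equation}

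\medskip

\emph{Step 3: the functions $F_f$.} Put $\mathbf f(c)=(f_i(c))_i\in\ell^p$, and
let $Y$ be the span of these finitely many vectors. We start with $L=L_0$ and
\[
F(\omega,\omega')=L_0^{-1/2}\sum_{k=1}^{L_0}\mathbf f\big(c(k,\ba_{x,x'})\big)\,
e^{i(t_k+t_k')},
\]
which belongs to $\cM_{L_0}(Y)$. Fix $\omega'$ and $\mu\in\cR_{L_0}$. The terms
of this sum are martingale differences with respect to $\mu$ and the coordinate
filtration of $\SK^{L_0}$. By \eqref{game}, the square function of the $i$-th
component is everywhere at most $\|f_i\|_J$. Burkholder's inequality
$\|\sum d_k\|_p\leq C_p\|(\sum|d_k|^2)^{1/2}\|_p$, see \cite{Bu}, applied to each
component, gives $\|F(\cdot,\omega')\|_{L^p(\mu;Y)}\leq C_p$. The same holds in
the other variable. By Lemma \ref{L_sigma}, $\sigma_*(F)\leq K$ for some $K$
depending only on $p$.

With the constants of Lemma \ref{L_double}, choose $\la_0\geq\la_1$ so that
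\[
\prod_{m\geq1}\Big(1+C\big((\tfrac43)^m\la_0\big)^{-\frac1{2p}}\Big)\leq2,
\]
and then $r$ so that $\|F/K\|_\infty\leq(4/3)^r\la_0$. Starting from $F/K$, apply
that lemma $r$ times, with $\la=(4/3)^m\la_0$ for $m=r,\dots,1$, and multiply the
result by $K$. With $L=2^rL_0$, we obtain $F^\star\in\cM_L(Y)$ such that
\[
\|F^\star\|_\infty\leq K\la_0,\qquad
\pi_kF^\star(x,x')=L^{-1/2}\,\mathbf f\big(c(k,\ba_{x,x'})\big).
\]
Now convolve $F^\star$ in $(t,t')$ with $4\prod_k(1+\cos t_k)(1+\cos t'_k)$. This
preserves the diagonal coefficients, multiplies the supremum by at most $4$, and
gives a $Y$-valued function with components in $\cM^1_L$. Let $F_{f_i}$ be its
$i$-th component. Every linear relation among the $f_i$ is satisfied by the
components of the vectors in $Y$, so $f_i\mapsto F_{f_i}$ extends linearly to
$E_J$. By \eqref{Sb}, $S\pi F_f=f$.
\end{proof}

\subsection{Passing to holomorphic functions}\label{S25}

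For $G\in H^\infty(W)$, let
\[
G^\circ(z,\zeta,z',\zeta')=\lim_{n\to\cU}\frac1{n^2}\sum_{a,b=1}^n
G(z+2\pi a,\zeta,z'+2\pi b,\zeta').
\]
By Montel's theorem, $G\mapsto G^\circ$ is a contractive projection of
$H^\infty(W)$ onto the functions which are $2\pi$-periodic in $z$ and $z'$. For
real $\theta,\theta'$, the function $G^\circ(\cdot,\theta,\cdot,\theta')$ is
bounded and holomorphic in $\{y,y'>0\}$. Let $G_{\alpha,\alpha'}(\theta,\theta')$
be the coefficient of $e^{i(\alpha z+\alpha'z')}$ in its expansion. Bessel's
inequality gives
\begin{equation}\label{bessel}
\sum_{\alpha,\alpha'}|G_{\alpha,\alpha'}(\theta,\theta')|^2\leq\|G\|_\infty^2.
\end{equation}
For $\alpha,\alpha'\geq1$, compute this coefficient at the heights $y=1/\alpha$
and $y'=1/\alpha'$. We see that it extends holomorphically to
$2|v|<1/(\alpha\alpha')$, $2|v'|<1/\alpha'$, and is bounded there by
$e^2\|G\|_\infty$. By Cauchy's estimates, at real points
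\begin{equation}\label{lip}
|\partial_\theta G_{\alpha,\alpha'}|\leq15\,\alpha\alpha'\|G\|_\infty,\qquad
|\partial_{\theta'}G_{\alpha,\alpha'}|\leq15\,\alpha'\|G\|_\infty.
\end{equation}

\begin{lemma}\label{L_real}
Fix $\Lambda$, $L$, $N$ and $\e>0$. Let $\varphi$ be a trigonometric polynomial
with $\varphi(\theta_0)=1$ for some $\theta_0\in2\pi\mathbb Q$. Then there are
linear maps $\rho:\cM^1_L\to\cT$ and $\Pi:H^\infty(W)\to\cD_L$, and a bounded
interval $A\subset(N,\infty)$, such that
\begin{enumerate}
\item $|\rho F(s,\theta,s',\theta')|\leq|\varphi(\theta)|\,\|F\|_\infty$;
\item $\|\Pi\|\leq2$ and $\|\Pi\iota\rho F-\pi F\|\leq\e\|F\|_\infty$;
\item the frequencies of $\rho F$ in $s$ lie in $A$, and $\Pi G$ depends only on
the $G_{\alpha,\alpha'}$ with $\alpha\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Lambda$ with $\{0,\dots,d-1\}$. The polynomials
\[
\psi_a(\theta)=\Big|\frac1d\sum_{r=0}^{d-1}e^{ir(\theta-2\pi a/d)}\Big|^2,
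\qquad a\in\Lambda,
\]
are nonnegative, have degree less than $d$ and sum $1$, and satisfy
$\psi_a(2\pi a'/d)=\delta_{aa'}$. Let $H$ be a large multiple of $d$ with
$H\theta_0\in2\pi\SZ$. Define the integers
\[
m'_L<N'_L<m'_{L-1}<\dots<m_1'<N'_1<m_1<N_1<\dots<m_L<N_L
\]
by letting the first be $H$, and each of the others the cube of the previous one.
Put
\[
\rho F=\varphi(\theta)\sum_{x,x'\in\Lambda^L}\
\Big(\prod_{k=1}^L\psi_{x_k}(m_k\theta)\,\psi_{x'_k}(m'_k\theta')\Big)\,
F\big(x,(N_ks)_k;\,x',(N'_ks')_k\big).
\]
Property (1) is clear. Consider a term of $F$ which, as a function of $\omega$,
has the form \eqref{basic}. Summing in $x_{k+1},\dots,x_L$ removes the
corresponding factors $\psi$. So this term produces frequencies $(\alpha,\eta)$
with
\[
N_k/2\leq\alpha\leq2N_k,\qquad|\eta|\leq dLm_k+\deg\varphi.
\]
These belong to $\Sigma$ for large $H$, since $N_k=m_k^3$. The same holds for
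$(\alpha',\eta')$, and thus $\rho F\in\cT$.

Next, let
\[
\theta_k(x)=\theta_0+\frac{2\pi}d\sum_{j\leq k}\frac{x_j}{m_j},\qquad
\theta'_k(x')=\frac{2\pi}d\sum_{j\geq k}\frac{x'_j}{m'_j},
\]
and define $\Pi G\in\cD_L$ by
\[
(\Pi G)_k(x,x')=G_{N_k,N'_k}\big(\theta_k(x),\theta'_k(x')\big).
\]
Then (3) holds with $A=[N_1/2,2N_L]$. By the choice of the scales,
\[
N_kN'_k\,|\theta_k(x)-\theta_L(x)|+N'_k\,|\theta'_k(x')-\theta'_1(x')|
\leq8\pi/H.
\]
So, by \eqref{lip}, we may evaluate all the $L$ coefficients at the single point
$(\theta_L(x),\theta_1'(x'))$, with an error of at most $120\pi\|G\|_\infty/H$ in
each. Now \eqref{bessel} gives $\|\Pi\|\leq2$ for large $H$.

Finally, distinct vectors $r\in\{-1,0,1\}^L$ give distinct sums $\sum r_kN_k$,
and likewise for the $N_k'$. Hence
\[
(\iota\rho F)_{N_k,N'_k}(\theta,\theta')=\varphi(\theta)\sum
\prod_{j\leq k}\psi_{a_j}(m_j\theta)\prod_{j\geq k}\psi_{a'_j}(m'_j\theta')\,
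\pi_kF(a,a'),
\]
the sum being over $a_1,\dots,a_k,a'_k,\dots,a'_L\in\Lambda$. Modulo $2\pi$ we
have $m_j\theta_k(x)=2\pi x_j/d+O(1/H)$ for $j\leq k$, and
$m'_j\theta'_k(x')=2\pi x'_j/d+O(1/H)$ for $j\geq k$. Also
$\theta_k(x)\to\theta_0$. Therefore $\Pi\iota\rho F\to\pi F$ as $H\to\infty$.
Since $\cM^1_L$ has finite dimension, (2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}\label{S26}

Let $\cF_j$ consist of the functions $f_i$, $i\in I_j$, from Lemma \ref{L_trace},
together with the Walsh functions in $\cW_{n_{j+1}}$. Then
$\#\cF_j\leq2q_j^{40}$, and $\|f\|\leq1$ for $f\in\cF_j$. Take $p=410$. For each
$J$, the family
\[
q_j^{-1/10}\,\SE_Jf,\qquad f\in\cF_j,\quad j\geq1,
\]
satisfies the hypotheses of Proposition \ref{P_lift}, because
$\sum_j2q_j^{-1}<1$.

Choose disjoint arcs in $\ST$ centered at points
$\vartheta_J\in2\pi\mathbb Q$. Let $\varphi_J$ be a power of
$(1+\cos(\theta-\vartheta_J))/2$ which is at most $2^{-J}$ off the $J$-th arc, so
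that $\sum_J\varphi_J\leq2$. For $J=1,2,\dots$ in turn, apply Proposition
\ref{P_lift}, and then Lemma \ref{L_real} with $\varphi=\varphi_J$, in such a way
that the intervals $A=A_J$ are disjoint. Put $R_Jf=\rho F_f$. If $\e=\e_J$ is
small enough, then $S\Pi\iota R_J$ is within $1/2$ of the identity of $E_J$. So
the operator $Q_J=(S\Pi\iota R_J)^{-1}S\Pi$, from $H^\infty(W)$ to $E_J$,
satisfies
\[
\|Q_J\|\leq4,\qquad Q_J\,\iota R_J=\mathrm{id}.
\]
Also $|R_J\SE_Jf|\leq C\,q_j^{1/10}\varphi_J(\theta)$ for $f\in\cF_j$, with $C$
independent of $j$ and $J$. Since the $\cF_j$ span $E$, the series
$Rf=\sum_JR_J\SE_Jf$ converges boundedly for every $f\in E$. It defines a linear
map $R:E\to\cT$ with
\begin{equation}\label{R}
\|Rf\|_\infty\leq C\,q_j^{1/10},\qquad f\in\cF_j.
\end{equation}
As the $A_J$ are disjoint, $Q_J\iota Rf=\SE_Jf$.

For $g\in E$, define $\phi_g\in X^*$ by
\[
\phi_g(x)=\lim_{J\to\cU}\langle Q_JU'x,g\rangle.
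\]
This is linear in $g$. Using $U'U=\iota$ and $\|\cdot\|_{L^2}\leq\|\cdot\|_J$, we
get, with constants now depending on $U$ and $U'$,
\begin{equation}\label{phi}
\|\phi_g\|\leq C\|g\|_*,\qquad\phi_g(URf)=\langle f,g\rangle,\qquad
\sum_{w\in\cW_n}|\phi_w(x)|^2\leq C\|x\|^2.
\end{equation}

Write $T_{n_1}=\sum_{i\in I_0}g_i\otimes f_i$ with $I_0$ finite. For $i$ in the
disjoint union of the $I_j$, $j\geq0$, put $\phi_i=\phi_{g_i}$ and $x_i=URf_i$.
By Lemma \ref{L_trace}, \eqref{R} and \eqref{phi}, we have
$\sum_{i\in I_j}\|\phi_i\|\|x_i\|\leq Cq_j^{-1/10}$ for $j\geq1$. H\"older's
inequality then gives
\[
\sum_{i\in I_j}\big(\|\phi_i\|\,\|x_i\|\big)^\gamma\leq
C\,q_j^{40(1-\gamma)-\gamma/10},
\]
so \eqref{sum} holds whenever $400/401<\gamma\leq1$.

To check \eqref{trace}, it suffices to consider the partial sums over
$I_0\cup\dots\cup I_j$. Over this set $\sum g_i\otimes f_i=T_n$, with
$n=n_{j+1}$. By bilinearity, \eqref{Tn}, \eqref{R} and \eqref{phi},
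\[
\sum\phi_i(x_i)=2^{-n}\sum_{w\in\cW_n}\langle w,w\rangle=1,
\]
while for $x\in X$
\[
\Big\|\sum\phi_i(x)\,x_i\Big\|=\Big\|2^{-n}\sum_{w\in\cW_n}\phi_w(x)\,URw\Big\|
\leq C\,2^{-n/2}q_j^{1/10}\|x\|.
\]
The last quantity tends to $0$, since $2^{n}\geq q_j^{12}$. This proves Theorem
\ref{th3}, and with it Theorem \ref{th1}.\qed

\section{Extension of Theorem \ref{th1} to symmetric domains}\label{S3}

Let us call a domain $D$ \emph{admissible} if $\iota$ factors through
$H^\infty(D)$. By Theorem \ref{th3}, it is enough to show that the domains in
Theorem \ref{th2} are admissible. If $D_0$ is admissible and $H^\infty(D_0)$ is
isomorphic to a complemented subspace of $H^\infty(D)$, then $D$ is admissible.
This applies in particular when $D_0$ is a holomorphic retract of $D$. We refer
to \cite{FK} for symmetric cones, and to \cite{Lo} for the realization of
symmetric domains as Siegel domains.

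\begin{lemma}\label{L_models}
The following domains are admissible:
\begin{enumerate}
\item $\SD^4$, $\SD^2\times\SB_2$ and $\SB_2\times\SB_2$;
\item the product of a disc with the Lie ball of $\SC^m$, $m\geq3$;
\item the tube $\cH_3$ over the cone of positive definite real symmetric
$3\times3$ matrices.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $(z,\zeta)\mapsto(z+i\zeta^2/2,\zeta)$ sends $\cB=\{v^2<y\}$ onto
$\{\Im z>|\zeta|^2/2\}$, so $\cB$ is biholomorphic to $\SB_2$. By Lemma
\ref{L_ext}, $\Gamma$ is bounded on $\cP$ and on $\cB$. Since $W$ is contained in
each of $\cP\times\cP$, $\cP\times\cB$ and $\cB\times\cB$, the operator $\iota$
factors by extension and restriction.

(2) The Lie ball is biholomorphic to the tube over a light cone, which retracts
onto the corresponding tube in $\SC^3$. So we may assume that $m=3$, and that the
tube is $\{(z,\zeta,z_2):y>0,\ v^2<y\Im z_2\}$. Let $z_3$ be the variable in the
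upper half-plane, and write $z_2=z'+\zeta'$, $z_3=z'-\zeta'$. The product becomes
\[
\big\{y>0,\quad|v'|<y',\quad v^2<y(y'+v')\big\}.
\]
This domain contains $W$, and on it Lemma \ref{L_ext} gives
$|\widetilde f|\leq Ce^{v^2/y}e^{-y'-v'}\|f\|_\infty\leq C\|f\|_\infty$.

(3) For $f\in\cT$ and $Z\in\cH_3$, let
\[
Uf(Z)=e^{2i(Z_{33}-i)}\,\widetilde f(Z_{11},Z_{13},Z_{22},Z_{23}).
\]
Since $(\Im Z_{k3})^2<\Im Z_{kk}\,\Im Z_{33}$ for $k=1,2$, Lemma \ref{L_ext} shows
that $U$ is bounded into $H^\infty(\cH_3)$. On $W$ we have $v^2/y+v'^2/y'<1$, so
\[
(z,\zeta,z',\zeta')\longmapsto
\begin{pmatrix}z&0&\zeta\\0&z'&\zeta'\\\zeta&\zeta'&i\end{pmatrix}
\]
maps $W$ into $\cH_3$. If $U'$ is composition with this map, then $U'U=\iota$.
\end{proof}

\begin{lemma}\label{L_irred}
An irreducible bounded symmetric domain which is neither a ball nor a Lie ball is
admissible.
\end{lemma}

\begin{proof}
Such a domain $D$ is either of tube type with rank $r\geq3$, or not of tube type
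with rank $r\geq2$. Let $\Omega$ be the associated symmetric cone, in the simple
Euclidean Jordan algebra $V$ with identity $\mathbf e$.

In the first case we pass to a corner of $V$, much as in \cite[\S3]{BG}. Here
$D\cong V+i\Omega$, and $V$ consists of the Hermitian $r\times r$ matrices over
the reals, the complex numbers, the quaternions or (if $r=3$) the octonions; see
\cite[Ch.~V]{FK}. The real symmetric matrices in the upper left $3\times3$ corner
form a subalgebra $V'$, with identity $\mathbf e'$. The map
$Z\mapsto Z+i(\mathbf e-\mathbf e')$ sends $\cH_3$ into $V+i\Omega$. By
self-duality of the two cones, the orthogonal projection onto $V'$ sends $\Omega$
into the cone of $V'$. So $\cH_3$ is a retract of $D$.

In the second case there is $b\geq1$ such that $D$ is biholomorphic to the convex
domain
\[
\big\{(z,\xi)\in V^{\SC}\times(\SC^b)^r:\ \Im z-\Theta(\xi,\xi)\in\Omega\big\},
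\]
where $\Theta$ is an $\Omega$-positive Hermitian map with
$\langle\Theta(\xi,\xi),e_k\rangle=|\xi_k|^2$ for a Jordan frame $e_1,\dots,e_r$.
Let $V_0=\{e_1,e_2\}^\perp$. Average over the translations of $z$ by large cubes
in $V_0$, and take the limit along $\cU$. This gives a contractive projection of
$H^\infty(D)$ onto the $V_0$-invariant functions. These are locally constant
along the cosets of $V_0^{\SC}$. By convexity, they are exactly the bounded
holomorphic functions on the image of $D$ under
$(z,\xi)\mapsto(\langle z,e_1\rangle,\langle z,e_2\rangle,\xi)$. This image is
\[
\big\{\Im z_1>|\xi_1|^2,\ \Im z_2>|\xi_2|^2\big\}\cong
\SB_{b+1}\times\SB_{b+1}\times\SC^{b(r-2)},
\]
which retracts onto $\SB_2\times\SB_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{L_irred}, we may assume that every irreducible factor of $D$ is a
ball or a Lie ball. There are then at least two factors. If one of them is a Lie
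ball, then $D$ retracts onto the product of this factor with a disc, and Lemma
\ref{L_models}(2) applies. Otherwise $D$ is a product of balls, different from
$\SD\times\SB_m$ and $\SD^3$. Its factors can be divided into two groups, each of
total dimension at least two, and each group retracts onto $\SD^2$ or $\SB_2$.
Now use Lemma \ref{L_models}(1).
\end{proof}

\section{An application: approximation of holomorphic maps}\label{S4}

\subsection{Proof of Corollary \ref{cor1}(1)}

The equivalence of this statement with the failure of the AP is known, see
\cite{Mu}; we recall the implication that we need. The space $H^\infty(D)$ is
weak$^*$ closed in $L^\infty(D)$, so it is the dual of a quotient $X_0$ of
$L^1(D)$. The evaluations $\delta_z$ belong to the unit ball of $X_0$ and depend
holomorphically on $z$. If $T:X_0\to Z$ is bounded and $e^*\in Z^*$, then $T^*e^*$
is the function $z\mapsto e^*(T\delta_z)$. Hence
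\begin{equation}\label{norm}
\|T\|=\sup_{z\in D}\|T\delta_z\|.
\end{equation}
Since $X_0^*$ fails the AP, there is a compact operator $T$ from $X_0$ into some
Banach space $Z$ which is not a norm limit of finite rank operators; see
\cite[Theorem 1.e.5]{LT}. The map $z\mapsto T\delta_z$ is holomorphic with
relatively compact range. By \eqref{norm}, its uniform distance to
$\sum_jh_j(z)e_j$ equals $\|T-\sum_jh_j\otimes e_j\|$, which is bounded
away from zero.\qed

\subsection{Proof of Corollary \ref{cor1}(2)}

Send $h\in H^\infty(D)$ to the weak$^*$ limit in $A(D)^{**}$, along $\cU$, of the
dilates $h((1-\frac1k)\,\cdot\,)$. In the other direction, send
$\xi\in A(D)^{**}$ to the bounded holomorphic function $z\mapsto\xi(\delta_z)$.
These two contractions compose to the identity of $H^\infty(D)$, so $A(D)^{**}$
fails the AP. The uniform approximation property implies the AP, and passes from
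a Banach space to its bidual \cite{LT2}. So $A(D)$ does not have it.\qed

\begin{remark}
Integration in all but four variables projects $H^\infty(\ST^\infty)$ onto
$H^\infty(\SD^4)$. Thus $H^\infty(\ST^\infty)$ also fails the AP, and so does the
space of bounded Dirichlet series in the right half-plane, which is isometric to
it by the Bohr correspondence.
\end{remark}

\end{document}
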